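\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\def\A{\mathbb{A}}
\def\F{\mathbb{F}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\lri{\mathfrak{o}}
\def\p{\mathfrak{p}}
\def\kk{\mathfrak{K}}
\def\cO{\mathcal{O}}
\def\cK{\mathcal{K}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[theo]{Definition}
\numberwithin{equation}{section}

\title[Cell coverings over all local fields]{Cell coverings over all local fields with applications to Igusa zeta functions and Chevalley groups}
\author{Claude}
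\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Cell decomposition, $\p$-adic integration, Positive characteristic, Igusa zeta function, Log canonical threshold, Jet schemes, Chevalley groups}
\subjclass[2020]{11S40, 03C98, 14B05, 14E18, 20G25}

\begin{abstract}
We prove a substitute for cell decomposition which is uniform over all non-Archimedean local fields, with no restriction on the characteristic, the residue characteristic or the ramification. The solutions of any system of congruences modulo $\p^m$ in $n$ variables form a union of $q^{o(m)}$ polynomially embedded polydiscs, where $q$ is the size of the residue field and the term $o(m)$ depends only on $n$. Resolution of singularities is not used. It follows that point counts over finite rings are bounded in terms of dimensions of jet schemes, and that in positive characteristic $|f|^{-s}$ is locally integrable whenever $s$ is below the log canonical threshold. We obtain geometric formulae for the abscissae of convergence of Igusa zeta functions of polynomials over finite fields, and of the zeta functions counting conjugacy classes and double cosets for Chevalley groups over function fields of any characteristic.
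\end{abstract}

\maketitle

\section{Introduction}

We give a method for estimating $\p$-adic integrals which applies to all non-Archimedean local fields at once. Let $K$ be such a field, with valuation $v$, valuation ring $\lri$, maximal ideal $\p=\pi\lri$, and residue field $\kk$ of cardinality $q$ and characteristic $p$. Many counting problems come down to the numbers $|X(\lri/\p^m)|$, where $X$ is an affine scheme over $\lri$. There are two general tools for studying them: resolution of singularities, as used by Igusa \cite{Igusa}, and the cell decomposition of Denef \cite{Denef} and Pas \cite{Pas}. With the second tool, Berman, Derakhshan, Onn and Paajanen \cite{BDOP} showed that, for large $p$, the numbers of conjugacy classes and of parabolic double cosets in the congruence quotients of a Chevalley group depend only on $q$ and $m$. They also drew attention to the primes which the method leaves out \cite[\S8.2]{BDOP}. Both tools belong to characteristic zero, and in general they reach a field of characteristic $p$ only when $p$ is large in terms of $X$. Over a fixed field such as $\F_2((t))$ no cell decomposition is known, and even the exponential growth rate of $|X(\lri/\p^m)|$ has not been tied to the geometry of $X$.

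Our main result replaces cell decomposition by a covering with subexponentially many pieces. Let $\overline{\lri}$ be the valuation ring of an algebraic closure of $K$. By a \emph{cell} we mean a polynomial map $\phi\in\lri[u_1,\dots,u_n]^n$ which is injective on $\overline{\lri}^n$ and whose Jacobian determinant has constant non-zero absolute value there. Its \emph{image} is $\phi(\lri^n)$. Let $\lri\langle x\rangle$ be the ring of power series in $x=(x_1,\dots,x_n)$ over $\lri$ whose coefficients tend to zero. The cell $\phi$ is \emph{adapted to $f\in\lri\langle x\rangle$ modulo $\p^m$} if
\[
f\circ\phi\in\p^m\lri\langle u\rangle\qquad\text{or}\qquad f\circ\phi\in c\,(1+\p\lri\langle u\rangle)\ \text{ for some $c\in\lri\smallsetminus\p^m$.}
\]
In the second case the valuation and the angular component of $f$ are constant on the image.

\begin{thmABC}\label{thm-cells}
Let $n,r\geq1$ and $\eps>0$. There is a constant $C=C(n,r,\eps)$ with the following property. For every non-Archimedean local field $K$, all $f_1,\dots,f_r\in\lri\langle x_1,\dots,x_n\rangle$ and all $m\geq1$, the set $\lri^n$ is covered by the images of at most $q^{\eps m+C}$ cells, each of degree at most $C$ and adapted to $f_1,\dots,f_r$ modulo $\p^m$.
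\end{thmABC}

The constant depends neither on the field nor on the functions, not even on their degrees. The statement is in the spirit of Yomdin's parametrizations \cite{Yomdin}. Non-Archimedean parametrization theorems were proved by Cluckers, Comte and Loeser \cite{CCL} in characteristic zero, and by Cluckers, Forey and Loeser \cite{CFL} in large residue characteristic.

A cell remains a cell over every finite extension of $K$, and its volume is read off from its Jacobian. This leads to an estimate of Lang--Weil type. Let $\Gr_m(X)$ be the Greenberg transform of $X$ \cite{Greenberg}, a scheme over $\kk$ whose set of $\kk$-points is $X(\lri/\p^m)$. For a scheme $Z$ over a field, let $J_m(Z)$ be the jet scheme representing $A\mapsto Z(A[t]/t^m)$.

\begin{thmABC}\label{thm-count}
Let $n\geq1$ and $\eps>0$. There is a constant $C=C(n,\eps)$ such that the following hold for every non-Archimedean local field $K$, every closed subscheme $X\subset\A^n_\lri$ and every $m\geq1$.
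\begin{enumerate}
\item For every finite extension $K'/K$, with valuation ring $\lri'$,
\[
|X(\lri/\p^m)|\leq q^{\eps m+C}\,|X(\lri'/\p^m\lri')|^{1/[K':K]}.
\]
\item We have
\[
|X(\lri/\p^m)|\leq q^{\dim\Gr_m(X)+\eps m+C}\leq q^{\dim J_m(X_\kk)+\eps m+C}.
\]
\end{enumerate}
\end{thmABC}

For equations of degree $d$ over $\F_q[[t]]$, B\'ezout's theorem gives (2) with $d^{nm}$ in place of $q^{\eps m+C}$, and this loses the growth rate when $q$ is fixed. Earlier estimates of Lang--Weil type over finite rings, due to Aizenbud and Avni \cite{AA}, Cluckers, Glazer and Hendel \cite{CGH} and Nguyen \cite{Nguyen}, rest on resolution or motivic integration in characteristic zero. Theorem~\ref{thm-count} covers every characteristic and is uniform in the ramification and in $X$.

Our first application concerns Igusa's zeta function. Let $V$ be a smooth, geometrically irreducible variety and $f=(f_1,\dots,f_r)$ a non-zero tuple of regular functions on $V$. A \emph{divisor over $V$} is a smooth prime divisor $E$ on a smooth variety equipped with a birational morphism $\rho$ to $V$, not necessarily proper. Put
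\[
N_E=\min_i\ord_E(f_i\circ\rho),\qquad \nu_E=1+\ord_E(\Jac\rho).
\]
The log canonical threshold $\lct(f)$ is the infimum of the ratios $\nu_E/N_E$, taken over an algebraic closure of the ground field. When the ground field is $K$, let $\lct_K(f)$ be the supremum of the $s$ for which $\|f\|^{-s}$ is locally integrable on $V(K)$, where $\|f\|=\max_i|f_i|$. Finally, call a divisor $E$ over $\A^n_{\F_q}$ \emph{visible} if every non-empty open subset of $E$ has an $\F_q((t))$-point whose image under $\rho$ lies in $\F_q[[t]]^n$.

\begin{thmABC}\label{thm-lct}
\leavevmode
\begin{enumerate}
\item Let $V$ and $f$ be defined over a non-Archimedean local field $K$ of any characteristic. For every finite extension $K'/K$,
\[
\lct_K(f)\geq\lct_{K'}(f)\geq\lct(f),
\]
and $\lct(f)$ is the infimum of the numbers $\lct_{K'}(f)$.
\item Let $f$ be a non-zero tuple in $\F_q[x_1,\dots,x_n]$ whose zero scheme $X$ has an $\F_q$-point, and let $\lambda$ be the infimum of $\nu_E/N_E$ over the visible divisors. Then
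\[
|X(\F_q[t]/t^m)|=q^{(n-\lambda)m+o(m)}.
\]
In particular, the Igusa zeta function $\int_{\F_q[[t]]^n}\|f\|^s\,dx$ has abscissa of convergence $-\lambda$.
\end{enumerate}
\end{thmABC}

In characteristic zero such statements are classical consequences of Hironaka's theorem; see \cite{Igusa} and \cite[Theorem 2.7]{VZ}. In positive characteristic the best general result known to us is that of Glazer and Hendel \cite{GH}, who bound the integrability exponent at a point from below by the reciprocal of the multiplicity. They suggest comparing $\lct_K$ with the $F$-pure threshold. As the latter is at most $\lct$ by \cite{HW}, part (1) shows that it is also at most $\lct_K$. The passage from jet schemes to integrability is the step for which Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS} assumed resolution of singularities in their work on the Chevalley map. In that case the assumption was later avoided by means of an explicit resolution \cite{AAGKS}.

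Our second application is to the zeta functions of \cite{BDOP}, at all primes. Let $G$ be a Chevalley group over $\Z$. Let $H$ be either $G$, acting on $G$ by conjugation, or a product $P_1\times P_2$ of standard parabolic subgroups, acting on $G$ from the left and the right. For a finite ring $R$ let $c(R)$ be the number of orbits of $H(R)$ on $G(R)$. This is the class number in the first case, and the dimension of a Hecke module of intertwining operators in the second. Put
\[
Y=\{(h,g)\in H\times G: h\cdot g=g\},\qquad e_m(p)=\dim J_m(Y_{\F_p})-m\dim H.
\]

\begin{thmABC}\label{thm-groups}
Let $G$ and $H$ be as above.
\begin{enumerate}
\item For every $\eps>0$ there is a constant $C$ such that $c(\lri/\p^m)\leq q^{e_m(p)+\eps m+C}$ for all compact discrete valuation rings $\lri$ and all $m\geq1$.
\item For every $q$ the limit $\alpha(q)=\lim_{m}m^{-1}\log_q c(\F_q[t]/t^m)$ exists. One has $\alpha(q)\leq\alpha(q^l)$ for all $l\geq1$, and $\sup_l\alpha(p^l)=\sup_m e_m(p)/m$ for every prime $p$.
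\item Let $\cO$ be a ring of $S$-integers in a global field of characteristic $p>0$. The series $\sum_{0\neq I\lhd\cO}c(\cO/I)\,|\cO/I|^{-s}$ has abscissa of convergence
\[
\sup_{m\geq1}\frac{e_m(p)+1}{m}.
\]
In particular, the abscissa depends on $\cO$ only through $p$.
\end{enumerate}
\end{thmABC}

Part (3) is an analogue, for these series, of the theorem of Avni, Klopsch, Onn and Voll \cite{AKOV} on the invariance of representation growth under change of the number field.

To prove Theorem~\ref{thm-cells} we pass to an ultraproduct of local fields, as in \cite{BDOP}. Its residue characteristic may now be positive, so quantifier elimination is unavailable. What survives is that certain modules of K\"ahler differentials are torsion-free, which we deduce from a theorem of Gabber and Ramero \cite{GR}. At a sufficiently generic point we choose coordinates whose Jacobian is nearly as large as possible. This bounds all first derivatives, and the absence of torsion then bounds all higher Taylor coefficients. A truncated Taylor series is the required cell, and by compactness finitely many coordinate systems suffice. Measuring a valuation by its differentials is an idea of Temkin \cite{Temkin}; see also Canton \cite{Canton}. The Taylor expansions are a form of Dwork's generic discs, and the reduction to bounded degree follows Yomdin.

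\subsection{Notation}
Local fields are non-Archimedean, with $v(\pi)=1$ and $|\pi|=q^{-1}$, and $\mu$ is the Haar measure on $K^n$ with $\mu(\lri^n)=1$. The valuation ring of a general valued field $F$ is $\cO_F$. For a polynomial or a tuple of polynomials $g$, we write $v(g)$ for the least valuation of a coefficient, and we call $g$ \emph{primitive} if $v(g)=0$. Congruences between polynomials or power series are meant coefficientwise. For a cell $\phi$ we put $j(\phi)=v((\Jac\phi)(0))$.

\subsection{Organization of the paper}
Section~\ref{sec-diff} contains the valuation theory. Theorems~\ref{thm-cells}, \ref{thm-count}, \ref{thm-lct} and \ref{thm-groups} are proved in Sections~\ref{sec-cells}, \ref{sec-count}, \ref{sec-lct} and \ref{sec-groups}, respectively. Section~\ref{sec-remarks} discusses what remains open.

\section{Differentials in ultraproducts of local fields}\label{sec-diff}

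\subsection{}
We regard valued fields as structures for the language of rings with a predicate for the valuation ring. Valuations in this section may have any rank. Let $\cK=\prod_jK_j/\mathfrak{U}$ be an ultraproduct of local fields, where $\mathfrak{U}$ is a non-principal ultrafilter on $\N$. Besides \L o\'s's theorem we use two standard facts. Every countable subset of $\cK$ lies in a countable elementary substructure. Moreover $\cK$ is $\aleph_1$-saturated, so a countable family of definable sets with the finite intersection property has a common point.

\subsection{}
The following is the one deep result used in the proof of Theorem~\ref{thm-cells}.

\begin{theo}[{\cite[Theorem 6.5.20]{GR}}]\label{thm-GR}
Let $L\subset F$ be an extension of valued fields with $L$ algebraically closed. Then $\Omega_{\cO_F/\cO_L}$ is a torsion-free $\cO_F$-module.
\end{theo}

\begin{prop}\label{prop-torsion}
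Let $L$ be an elementary substructure of $\cK$ and let $L\subset F\subset\cK$ be an intermediate field. Then $\Omega_{\cO_F/\cO_L}$ is torsion-free.
\end{prop}

\begin{proof}
Every extension of degree $e$ of a local field, separable or not, has a basis whose $\lri$-span is a valuation ring of the extension. For each $e$ this is a first-order statement, since an algebra of dimension $e$ is described by its structure constants. So it holds in $\cK$ and in $L$.

Let $L'/L$ be a finite extension, and choose a basis $b_1,\dots,b_e$ such that $\cO_{L'}:=\bigoplus_i\cO_Lb_i$ is a valuation ring of $L'$. This ring is finite over $\cO_L$ and integrally closed, so it is the integral closure of $\cO_L$ in $L'$. The structure constants of the $b_i$ satisfy the formula which says that they define a field in which the integral span of the basis is a valuation ring. As $L$ is an elementary substructure, they satisfy it in $\cK$. Hence $\cK\otimes_LL'$ is a field and $\bigoplus_i\cO_\cK b_i$ is a valuation ring of it. Intersecting with the subfield $F\otimes_LL'$, we see that $\bigoplus_i\cO_Fb_i=\cO_F\otimes_{\cO_L}\cO_{L'}$ is a valuation ring of $F\otimes_LL'$. Its intersection with $L'$ is $\cO_{L'}$.

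Now take the union over all $L'$ in an algebraic closure $\overline L$. Then $R=\cO_F\otimes_{\cO_L}\cO_{\overline L}$ is the valuation ring of a valued field extending $\overline L$. By Theorem~\ref{thm-GR}, the module
\[
\Omega_{R/\cO_{\overline L}}=R\otimes_{\cO_F}\Omega_{\cO_F/\cO_L}
\]
is torsion-free. The ring $R$ is torsion-free and integral over $\cO_F$, hence faithfully flat. Therefore $\Omega_{\cO_F/\cO_L}$ embeds in this module.
\end{proof}

\subsection{}
In positive residue characteristic, a bound on first derivatives does not by itself bound the higher Taylor coefficients. The next proposition shows that it does so when the differentials have no torsion.

\begin{prop}\label{prop-taylor}
Let $L\subset F=L(x_1,\dots,x_n)$ be valued fields, where the $x_i$ lie in $\cO_F$ and are algebraically independent over $L$. Let $\theta\neq0$ lie in the maximal ideal of $\cO_L$. Assume that $\Omega_{\cO_F/\cO_L}$ is torsion-free and that, for some $M\in\N$, the derivations $\theta^M\partial/\partial x_i$ preserve $\cO_F$. Then there are $y_1,\dots,y_n\in\cO_F$ and a homomorphism of $L$-algebras
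\[
T:F\to F[[u_1,\dots,u_n]],\qquad T(z)=z+\sum_{\alpha\neq0}T_\alpha(z)u^\alpha,
\]
such that $T(y_i)=y_i+\theta^3u_i$ for all $i$, and
\begin{equation}\label{eq-taylor}
T_\alpha(\cO_F)\subset\theta^{|\alpha|+1}\cO_F\qquad\text{for all }\alpha\neq0.
\end{equation}
\end{prop}

\begin{proof}
For $y\in\cO_F^n$ put $\Jac y=\det(\partial y_i/\partial x_k)$. Then $v(\Jac y)\geq-nMv(\theta)$, and $\Jac x=1$. So there is a largest integer $l\geq0$ such that $v(\Jac y)\leq-l\,v(\theta)$ for some $y\in\cO_F^n$. Fix such a $y$. Every $y'\in\cO_F^n$ satisfies
\[
v(\Jac y')>-(l+1)v(\theta)\geq v(\Jac y)-v(\theta).
\]
Since $\Jac y\neq0$, the $dy_i$ form a basis of $\Omega_{F/L}$. By Cramer's rule, $\partial z/\partial y_i=\Jac y'/\Jac y$, where $y'$ is obtained from $y$ by replacing $y_i$ with $z$. Hence
\begin{equation}\label{eq-first}
\theta\,\partial z/\partial y_i\in\cO_F\qquad\text{for all }z\in\cO_F.
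\end{equation}
Being torsion-free, $\Omega_{\cO_F/\cO_L}$ embeds in its localization $\Omega_{F/L}$. So the identity $\theta\,dz=\sum_i(\theta\,\partial z/\partial y_i)\,dy_i$ already holds in $\Omega_{\cO_F/\cO_L}$. It follows that an $\cO_L$-derivation from $\cO_F$ to any $\cO_F$-module which vanishes on $y_1,\dots,y_n$ is annihilated by $\theta$.

The extension $F/L(y)$ is finite and separable. By Hensel's lemma, the substitution $y_i\mapsto y_i+\theta^3u_i$ extends uniquely to a homomorphism $T$ of the stated form. We prove \eqref{eq-taylor} by induction on $|\alpha|$. If $|\alpha|=1$, then $T_\alpha=\theta^3\partial/\partial y_i$ for some $i$, and \eqref{eq-first} applies. Let $|\alpha|\geq2$. For $z,z'\in\cO_F$ we have
\[
T_\alpha(zz')=zT_\alpha(z')+z'T_\alpha(z)+\sum_{\substack{\beta+\gamma=\alpha\\ \beta,\gamma\neq0}}T_\beta(z)T_\gamma(z'),
\]
and by induction the last sum lies in $\theta^{|\alpha|+2}\cO_F$. Thus $T_\alpha$ induces an $\cO_L$-derivation $\cO_F\to F/\theta^{|\alpha|+2}\cO_F$. It vanishes on the $y_i$ because $|\alpha|\geq2$. It is therefore annihilated by $\theta$, which is \eqref{eq-taylor}.
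\end{proof}

\section{Cell coverings}\label{sec-cells}

\subsection{Charts}
Let $F$ be a valued field. Fix a non-zero element $\theta$ of the maximal ideal of $\cO_F$ and polynomials $f_1,\dots,f_r\in\cO_F[x]$.

\begin{Def}[{\bf Charts}]\label{def-chart}
A \emph{chart} is a tuple $\Delta=(g_1,\dots,g_n,h,D)$, where $D\geq1$ is an integer and $g_1,\dots,g_n,h\in\cO_F[x]$ have degree at most $D$. Write $y_i=g_i/h$. The \emph{domain} $U_\Delta$ is the set of $a\in\cO_F^n$ such that $h(a)\neq0$, all $y_i(a)$ lie in $\cO_F$, and there is $\phi\in\cO_F[u]^n$ of degree at most $D$ with $\phi(0)=a$ and
\begin{align}
g\circ\phi&\equiv g(a)\pmod{\theta g(a)}&&\text{for }g\in\{h,f_1,\dots,f_r\},\label{eq-chart1}\\
g_i\circ\phi&\equiv(y_i(a)+\theta^3u_i)\,(h\circ\phi)\pmod{\theta^4h(a)}&&\text{for }1\leq i\leq n.\label{eq-chart2}
\end{align}
\end{Def}

The domain is defined by a first-order formula whose parameters are $\theta$ and the coefficients of the polynomials involved.

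\begin{lemma}\label{lem-chart}
Let $F=K$ be a local field. Then $U_\Delta$ is covered by the images of at most $D^n|\theta|^{-3n}$ cells of degree at most $D$ which are adapted to $f_1,\dots,f_r$ modulo every power of $\p$.
\end{lemma}

\begin{proof}
Let $a\in U_\Delta$ and let $\phi$ be as in Definition~\ref{def-chart}. By \eqref{eq-chart1}, $(h\circ\phi)/h(a)$ is a unit of $\lri\langle u\rangle$. Dividing \eqref{eq-chart2} by $h\circ\phi$, we get
\[
y\circ\phi=y(a)+\theta^3\psi,\qquad\text{where }\psi\in\lri\langle u\rangle^n\text{ and }\psi\equiv u\pmod\theta.
\]
By successive approximation, $\psi$ has a compositional inverse in $\lri\langle u\rangle^n$. In particular $\phi$ is injective on $\overline\lri^n$. The chain rule gives
\[
((\Jac y)\circ\phi)\cdot\Jac\phi=\theta^{3n}\Jac\psi,
\]
so both factors on the left are units of the Tate algebra $K\langle u\rangle$. Every such unit has the form $c(1+\pi g)$ with $c\in K^\times$ and $g\in\lri\langle u\rangle$. Hence $\phi$ is a cell, and $\Jac y$ does not vanish on its image. The cell is adapted to the $f_i$ by \eqref{eq-chart1}.

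It remains to count the different images which arise. Fix representatives for the $|\theta|^{-3n}$ cosets of $\theta^3\lri^n$ in $\lri^n$, and let $b$ represent $y(a)$. Put
\[
\sigma(u)=\phi\bigl(\psi^{-1}(u+\theta^{-3}(b-y(a)))\bigr)\in\lri\langle u\rangle^n.
\]
Then $\sigma(\lri^n)=\phi(\lri^n)$ and $y\circ\sigma=b+\theta^3u$. Neither $h$ nor $\Jac y$ vanishes at $\sigma(0)$. So $\sigma(0)$ is a simple solution of the $n$ equations $g_i=b_ih$, and by B\'ezout's theorem there are at most $D^n$ of these. By the formal inverse function theorem, the power series $\sigma$ is determined by $b$ and $\sigma(0)$. The bound follows.
\end{proof}

\subsection{Generic points}\label{sec-generic}
Let $\cK$ be as in Section~\ref{sec-diff}, and let $\pi\in\cK$ be the class of a sequence of uniformizers. Fix $N\in\N$ and a non-zero $\theta\in\cO_\cK$ whose valuation exceeds every integer. For $0\neq g\in\cK[x]$ and $a\in\cO_\cK^n$ put $g_a(u)=g(a+\theta^Nu)$. We say that $a$ is \emph{generic for $g$} if
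\begin{equation}\label{eq-generic}
v(g(a))\leq v(g_a)+v(\theta).
\end{equation}
This is a definable condition on $a$, and it implies $g(a)\neq0$.

\begin{lemma}\label{lem-grid}
Let $\Sigma$ be a finite set of non-zero polynomials over $\cK$. There is a finite set $\Lambda\subset\cO_\cK^n$ such that, for every $a\in\cO_\cK^n$, some point $a+\theta^N\tau$ with $\tau\in\Lambda$ is generic for all $g\in\Sigma$.
\end{lemma}

\begin{proof}
Let $d$ be the sum of the degrees of the members of $\Sigma$, and let $\Lambda=\{1,\pi,\dots,\pi^d\}^n$. The denominators in Lagrange's interpolation formula for this grid have valuation at most $nd^2$. Applying the formula to $P=\prod_{g\in\Sigma}g_a$, we find $\tau\in\Lambda$ with $v(P(\tau))\leq v(P)+nd^2$. By Gauss's lemma $v(P)=\sum_g v(g_a)$, and $v(g_a(\tau))\geq v(g_a)$ for each $g$. Hence
\[
v(g(a+\theta^N\tau))=v(g_a(\tau))\leq v(g_a)+nd^2\leq v(g_a)+v(\theta)
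\]
for all $g\in\Sigma$. Finally $v(g_a)=v(g_{a+\theta^N\tau})$, since these two polynomials differ by an integral translation of the variables.
\end{proof}

\begin{lemma}\label{lem-generic}
Let $L$ be an elementary substructure of $\cK$ containing $\theta$, and let $f_1,\dots,f_r\in\cO_L[x]$. If $a\in\cO_\cK^n$ is generic for every non-zero $g\in L[x]$, then $a\in U_\Delta$ for some chart $\Delta$ with coefficients in $L$.
\end{lemma}

\begin{proof}
The coordinates of $a$ are algebraically independent over $L$, so we may identify $F=L(a)$ with $L(x)$. We draw two consequences from \eqref{eq-generic}.

First, the coefficient of $u_i$ in $g_a$ is $\theta^N(\partial g/\partial x_i)(a)$. So $\theta^{N+1}z^{-1}\partial z/\partial x_i\in\cO_F$ for $z=g(a)$, and hence for all $z\in F^\times$. By Proposition~\ref{prop-torsion}, we may therefore apply Proposition~\ref{prop-taylor}. Let $y_1,\dots,y_n$ and $T$ be as it provides.

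Second, if $g\in\cO_L[x]$ is primitive, then so is $g(a+u)$, and therefore $v(g_a)\leq N\deg(g)\,v(\theta)$. Thus $g(a)$ divides a power of $\theta$ in $\cO_F$.

We claim that
\begin{equation}\label{eq-mult}
T(z)\equiv z\pmod{\theta z}\qquad\text{whenever $z\in\cO_F$ divides a power of $\theta$.}
\end{equation}
Indeed, let $l$ be the largest integer such that $z'=z/\theta^l$ lies in $\cO_F$. Then $z'$ divides $\theta$. By \eqref{eq-taylor}, $T(z')\equiv z'$ modulo $\theta^2$, hence modulo $\theta z'$. Multiplying by $\theta^l$ gives the claim.

Write $y_i=g_i(a)/h(a)$, where $g_1,\dots,g_n,h\in\cO_L[x]$ and at least one of them is primitive. Since $h(a)$ divides every $g_i(a)$, it divides a power of $\theta$. Condition \eqref{eq-chart1} is trivial for $g=0$ and is unchanged when $g$ is multiplied by a non-zero scalar. So we may assume that the $f_i$ are primitive. Choose $M$ such that $h(a)$ and all $f_i(a)$ divide $\theta^M$, and choose $D\geq M+2$ at least as large as the degrees of $h$ and of the $g_i$.

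Let $\phi_i$ be the sum of the terms of degree at most $D$ in $T(a_i)$. By \eqref{eq-taylor}, $\phi_i\in\cO_F[u]$ and $\phi_i\equiv T(a_i)$ modulo $\theta^{D+2}$. As $T$ is a homomorphism of $L$-algebras,
\[
g\circ\phi\equiv T(g(a))\pmod{\theta^{M+4}}\qquad\text{for all }g\in\cO_L[x].
\]
Now \eqref{eq-chart1} follows from \eqref{eq-mult}, and \eqref{eq-chart2} follows from the identity $T(g_i(a))=(y_i+\theta^3u_i)\,T(h(a))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-cells}}\label{sec-proofA}
We first treat polynomials $f_i$ of degree at most $d$, allowing $C$ to depend on $d$. Fix an integer $N\geq3n/\eps$. Suppose that no $C$ works. For each $j\geq1$, choose a local field $K_j$, polynomials $f_1^{(j)},\dots,f_r^{(j)}$ and a level $m_j$ for which the assertion fails with $C=j$. The cells $u\mapsto a+\pi^mu$ always give a covering of size $q^{nm}$ which is adapted modulo $\p^m$. Hence $nm_j>j$.

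Put $\theta_j=\pi_j^{\lceil m_j/N\rceil}$. Let $\cK$ be an ultraproduct of the $K_j$, and let $\theta,f_1,\dots,f_r$ be the classes of the corresponding sequences. Then $v(\theta)$ exceeds every integer, as required in Section~\ref{sec-generic}. Let $L$ be a countable elementary substructure containing $\theta$ and the coefficients of the $f_i$.

There are countably many polynomials and charts over $L$. By Lemma~\ref{lem-generic}, no point of $\cO_\cK^n$ is generic for all the non-zero polynomials while lying outside the domains of all the charts. By saturation there are a finite set $\Sigma$ of non-zero polynomials and charts $\Delta_1,\dots,\Delta_s$ such that every point which is generic for all members of $\Sigma$ lies in some $U_{\Delta_i}$. With $\Lambda$ as in Lemma~\ref{lem-grid}, we obtain
\[
\cO_\cK^n=\bigcup_{\tau\in\Lambda}\ \bigcup_{i=1}^s\ (U_{\Delta_i}-\theta^N\tau).
\]
This is a first-order statement with finitely many parameters. After choosing representatives for them, it holds in $K_j$ for infinitely many $j$.

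For such $j$, cover each $U_{\Delta_i}$ by Lemma~\ref{lem-chart}. If $\phi$ is one of the resulting cells, then $\phi-\theta_j^N\tau$ is a cell congruent to $\phi$ modulo $\p_j^{m_j}$. So it is still adapted to the $f_i^{(j)}$ modulo $\p_j^{m_j}$. Let $D$ be the largest of the integers occurring in the charts. We have covered $\lri_j^n$ by at most
\[
s\,|\Lambda|\,D^n\,q_j^{3n\lceil m_j/N\rceil}\leq s\,|\Lambda|\,D^n\,q_j^{\eps m_j+3n}
\]
adapted cells of degree at most $D$. Since $s$, $|\Lambda|$ and $D$ are independent of $j$, this contradicts the choice of $K_j$ when $j$ is large.

Now let $f_1,\dots,f_r\in\lri\langle x\rangle$ be arbitrary. Fix an integer $d\geq2n/\eps$ and put $k=\lceil m/d\rceil$. Divide $\lri^n$ into the $q^{nk}\leq q^{\eps m/2+n}$ balls $a+\pi^k\lri^n$. The coefficient of $x^\alpha$ in $f_i(a+\pi^kx)$ lies in $\p^{k|\alpha|}$, so this series is congruent modulo $\p^m$ to its truncation to degrees less than $d$. Apply the case already proved to these truncations, with $\eps/2$ in place of $\eps$. If $\phi$ is adapted to them modulo $\p^m$, then $a+\pi^k\phi$ is a cell adapted to the $f_i$ modulo $\p^m$. As $d$ depends only on $n$ and $\eps$, the theorem follows.\qed

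\section{Counting points over finite rings}\label{sec-count}

For an ideal $I\subset\lri[x]$ with zero scheme $X$, put
\[
W_m=\{a\in\lri^n: f(a)\in\p^m\text{ for all }f\in I\},
\]
so that $|X(\lri/\p^m)|=q^{nm}\mu(W_m)$. We say that a cell $\phi$ \emph{lies in $X$ modulo $\p^m$} if $f\circ\phi\equiv0$ modulo $\p^m$ for all $f\in I$. Let $K'/K$ be a finite extension. By the change of variables formula, $\phi(\lri'^{\,n})$ has measure $q^{-[K':K]j(\phi)}$. So if $\phi$ lies in $X$ modulo $\p^m$, then
\begin{equation}\label{eq-lower}
|X(\lri'/\p^m\lri')|\geq q^{[K':K](nm-j(\phi))}.
\end{equation}

\begin{cor}\label{cor-large}
Let $n\geq1$ and $\eps>0$. There is $C=C(n,\eps)$ such that, for all $K$, $I$ and $m$, the set $W_m$ is the union of the images of at most $q^{\eps m+C}$ cells of degree at most $C$ which lie in $X$ modulo $\p^m$. In particular, if $W_m$ is non-empty, one of these cells satisfies
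\[
\mu(W_m)\leq q^{-j(\phi)+\eps m+C}.
\]
\end{cor}

\begin{proof}
Use the balls $a+\pi^k\lri^n$ from the last paragraph of Section~\ref{sec-proofA}. For fixed $a$, the truncations of the polynomials $f(a+\pi^kx)$, with $f\in I$, form a submodule of a free $\lri$-module of rank at most $d^n$. Apply Theorem~\ref{thm-cells}, with $\eps/2$, to $d^n$ generators of this submodule. Keep the cells $a+\pi^k\phi$ whose images meet $W_m$. For these, only the first alternative in the definition of an adapted cell can occur, so they lie in $X$ modulo $\p^m$.
\end{proof}

The next lemma expresses the fact that the carries in $\pi$-adic arithmetic are terms of lower weight.

\begin{lemma}\label{lem-greenberg}
For every closed subscheme $X\subset\A^n_\lri$ we have $\dim\Gr_m(X)\leq\dim J_m(X_\kk)$.
\end{lemma}

\begin{proof}
Let $A$ be the perfection of $\kk[x_{il}:1\leq i\leq n,\ 0\leq l<m]$, and give $x_{il}$ weight $l$. Let $W_\lri(A)$ be $A[[\pi]]$ if $K$ has characteristic $p$, and $W(A)\otimes_{W(\kk)}\lri$ otherwise, where $W$ denotes Witt vectors. Its elements have unique expansions $\sum_l[b_l]\pi^l$ in Teichm\"uller representatives. For $f\in I$ write
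\[
f\Bigl(\sum_l[x_{1l}]\pi^l,\dots,\sum_l[x_{nl}]\pi^l\Bigr)\equiv\sum_{l<m}[f_{(l)}]\pi^l\pmod{\pi^m}.
\]
The elements $f_{(l)}$, for $f\in I$ and $l<m$, define the perfection of $\Gr_m(X)$.

Expanding the coefficients of $f$ and multiplying out, we write the left side as a sum of terms $[b]\pi^l$ in which $b$ has weight at most $l$. It is brought to normal form by repeated use of the rule
\[
[b]+[b']=[b+b']+\sum_{k\geq1}[s_k(b,b')]\pi^k.
\]
Since the Teichm\"uller map is multiplicative, $s_k$ is homogeneous of degree one in $b$ and $b'$, with exponents in $\Z[1/p]_{\geq0}$. So every carry arriving at $\pi^l$ has weight less than $l$. Hence $f_{(l)}$ has weight at most $l$, and its component of weight $l$ is the coefficient of $t^l$ in $\bar f(\sum_k x_{1k}t^k,\dots,\sum_k x_{nk}t^k)$, where $\bar f$ is the reduction of $f$. These components define $J_m(X_\kk)$.

Raise the $f_{(l)}$ to a common $p$-power to obtain ordinary polynomials, generating an ideal $\mathfrak{a}$. The zero set of the initial ideal of $\mathfrak{a}$ for our weights is contained in $J_m(X_\kk)$. As the weights are non-negative, this initial ideal has the same dimension as $\mathfrak{a}$.
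\end{proof}

\subsection{Proof of Theorem \ref{thm-count}}
We may assume that $W_m$ is non-empty. The cell given by Corollary~\ref{cor-large} satisfies $|X(\lri/\p^m)|\leq q^{nm-j(\phi)+\eps m+C}$, and (1) follows from \eqref{eq-lower}. If $K'/K$ is unramified of degree $l$, then
\[
|X(\lri'/\p^m\lri')|=|\Gr_m(X)(\F_{q^l})|\leq B\,q^{l\dim\Gr_m(X)},
\]
with $B$ independent of $l$. Letting $l\to\infty$ in (1) gives the first inequality in (2). The second is Lemma~\ref{lem-greenberg}.\qed

\section{Integration and log canonical thresholds}\label{sec-lct}

Let $f$ be a non-zero tuple in $\lri[x]$, and form the sets $W_m$ for the ideal which it generates. Let $\lambda_K(f)$ be the supremum of the $s$ for which $\|f\|^{-s}$ is integrable on $\lri^n$. For $s>0$ the integral is finite if and only if $\sum_m\mu(W_m)q^{ms}$ is finite. Hence
\begin{equation}\label{eq-lambda}
\lambda_K(f)=\liminf_{m\to\infty}\ -\frac1m\log_q\mu(W_m).
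\end{equation}
We shall also use the following formula, due to Musta\c{t}\u{a} \cite{Mustata} in characteristic zero and to Zhu \cite{Zhu} in general. If $V$ is a smooth variety over an algebraically closed field and $Z$ is the zero scheme of a non-zero tuple $f$, then
\begin{equation}\label{eq-jets}
\lct(f)=\dim V-\sup_{m\geq1}\frac{\dim J_m(Z)}{m}.
\end{equation}

\subsection{Cells and divisors}
The first lemma is well known.

\begin{lemma}\label{lem-diverge}
Let $V$, $f$ and a divisor $E$ over $V$ be defined over $K$. Suppose that $P\in E(K)$ lies on no other component of the divisor of $\Jac\rho$. Then $\|f\|^{-s}$ is not integrable near $\rho(P)$ for $s\geq\nu_E/N_E$.
\end{lemma}

\begin{proof}
Take analytic coordinates at $P$ in which $E$ is given by $z_1=0$. The map $\rho$ is injective outside a set of measure zero. Near $P$, the pull-back of the integrand is at least a positive constant times $|z_1|^{\nu_E-1-N_Es}dz$, which is not integrable.
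\end{proof}

In the other direction, cells give rise to divisors. The construction is modelled on the relation between cylinders of arcs and divisors in \cite{ELM,Zhu}. A discrete valuation of rank one on a finitely generated extension $F$ of a field $k$ is \emph{divisorial} if it is trivial on $k$ and the transcendence degree of its residue field over $k$ is one less than that of $F$.

\begin{lemma}\label{lem-divisor}
Let $k$ be a perfect field and $w$ a divisorial valuation on $F/k$. Extend $w$ to $F(u_1,\dots,u_n)$ as the Gauss valuation. Let $\phi\in\cO_F[u]^n$ satisfy $\Jac\phi\neq0$, and suppose that $w(g\circ\phi)>0$ for some non-zero $g\in k[x]$. Then there are a divisor $E$ over $\A^n_k$ and an integer $e\geq1$ such that
\[
w(g\circ\phi)=e\ord_E(g)\quad\text{for all }g\in k(x),\qquad\text{and}\qquad w(\Jac\phi)\geq e\,\nu_E.
\]
\end{lemma}

\begin{proof}
Since $\Jac\phi\neq0$, the map $g\mapsto g\circ\phi$ embeds $k(x)$ in $F(u)$. The restriction $w_0$ of $w$ to $k(x)$ is discrete, non-trivial, and non-negative on $k[x]$. Let $b$ be the transcendence degree of $F/k$. The residue field of $F(u)$ has transcendence degree $b+n-1$ over $k$, and at most $b$ over the residue field of $w_0$. So $w_0$ is divisorial. By Zariski's lemma \cite[Lemma 2.45]{KM}, $w_0=e\ord_E$ for a prime divisor $E$ on a normal variety mapping birationally to $\A^n_k$. As $k$ is perfect, we may shrink this variety so that both it and $E$ are smooth.

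Choose \'etale coordinates $z_1,\dots,z_n$ at the generic point of $E$ such that $z_1$ defines $E$. Then $dx_1\wedge\dots\wedge dx_n=g\,dz_1\wedge\dots\wedge dz_n$ with $\ord_E(g)=\nu_E-1$, and
\[
\Jac\phi=(g\circ\phi)\,\det\bigl(\partial(z_i\circ\phi)/\partial u_l\bigr).
\]
The derivations $\partial/\partial u_l$ do not decrease the Gauss valuation. So all entries of the matrix have valuation at least $0$, and those with $i=1$ have valuation at least $e$. Therefore $w(\Jac\phi)\geq e(\nu_E-1)+e$.
\end{proof}

The next lemma is where the bound on the degrees of the cells is needed.

\begin{lemma}\label{lem-loj}
Let $f$ be a non-zero tuple in $\lri[x]$, and let $h\in\lri[x]$ satisfy $h\equiv1$ modulo $\p$. Let $c$ be a positive rational number not exceeding the log canonical threshold of $f$ on $\{h\neq0\}\subset\A^n_K$. For every $D\geq1$ there is a constant $B$ such that all cells $\phi$ of degree at most $D$ satisfy
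\[
j(\phi)\geq c\,v(f\circ\phi)-B.
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be the polynomial map of degree $D$ whose coefficients are independent indeterminates $\xi$, and put $R=\overline K[\xi,1/h(\Phi(0))]$. Let $\mathfrak{b}\subset R$ be the ideal generated by the coefficients of the polynomials $f_i\circ\Phi$, and let $\delta=(\Jac\Phi)(0)\in R$.

Let $w$ be a divisorial valuation on the fraction field of $R$, over $\overline K$, which is non-negative on $R$ and has $w(\mathfrak{b})>0$. Apply Lemma~\ref{lem-divisor} to $\Phi$. The constant term of $h\circ\Phi$ is a unit of $R$, so $\ord_E(h)=0$, and we may regard $E$ as a divisor over $\{h\neq0\}$. Hence
\[
w(\delta)\geq w(\Jac\Phi)\geq e\,\nu_E\geq c\,eN_E=c\,w(\mathfrak{b}).
\]
Write $c=c_1/c_2$ with positive integers $c_1,c_2$. Integral dependence on a power of $\mathfrak{b}$ is tested by the divisors on the normalized blow-up of $\mathfrak{b}$; see \cite[Chapter 10]{HS}. So $z=\delta^{c_2}$ satisfies an equation
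\[
z^l+\gamma_1z^{l-1}+\dots+\gamma_l=0,\qquad\gamma_i\in\mathfrak{b}^{c_1i}.
\]
Now specialize $\xi$ to the coefficients of a cell $\phi$. These lie in $\lri$, and $h(\phi(0))$ is a unit, so each element of $R$ stays bounded as $\phi$ varies. Thus the value of $\gamma_i$ has valuation at least $i(c_1v(f\circ\phi)-B')$, for some $B'$ independent of $\phi$. The equation then gives $c_2\,j(\phi)\geq c_1v(f\circ\phi)-B'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-lct}}
(1) The two inequalities are local on $V$. Locally, $V$ is cut out in an open set $V'=\{h\neq0\}\subset\A^n_K$ by polynomials $g_1,\dots,g_b$ with independent differentials, and we may take the $f_i$ to be polynomials. Replace $(V,f)$ by $(V',(f,g))$. This adds $b$ to $\lct(f)$, by \eqref{eq-jets}, because the zero scheme is unchanged. It also adds $b$ to each $\lct_{K'}(f)$. Indeed, near any point of $V(K')$ the $g_i$ are part of a system of analytic coordinates, so the claim follows from Fubini's theorem and the description of the threshold as in \eqref{eq-lambda}. We may therefore assume that $V=V'$.

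Fix a point of $V(K)$. An affine change of variables turns a small ball around it into $\lri^n$. After scaling $f$ and $h$, we may assume that both have coefficients in $\lri$ and that $h\equiv1$ modulo $\p$. Theorem~\ref{thm-count}(1) and \eqref{eq-lambda} give
\[
\lambda_K(f)\geq\lambda_{K'}(f)\geq\lct_{K'}(f).
\]
For $\eps>0$ and rational $0<c\leq\lct(f)$, Corollary~\ref{cor-large} and Lemma~\ref{lem-loj} give
\[
\mu(W_m)\leq q^{-cm+\eps m+B+C}\qquad\text{for all }m,
\]
and so $\lambda_K(f)\geq\lct(f)$. Since the point was arbitrary, $\lct_K(f)\geq\lct_{K'}(f)$ and $\lct_K(f)\geq\lct(f)$. The latter inequality applies equally to $K'$.

Finally, every divisor over $V_{\overline K}$ is defined over some finite extension $K'$, over which it has a point as in Lemma~\ref{lem-diverge}. Hence $\inf_{K'}\lct_{K'}(f)\leq\lct(f)$.

(2) Let $K=\F_q((t))$, and let $\lambda'$ be the infimum of $j(\phi)/v(f\circ\phi)$ over all cells with $v(f\circ\phi)>0$. Corollary~\ref{cor-large} gives $\mu(W_m)\leq q^{-\lambda'm+\eps m+C}$.

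Conversely, let $\phi$ be such a cell and put $M=v(f\circ\phi)$. For $l\geq1$, the extension $K'=\F_q((t^{1/l}))$ has degree $l$ and is isomorphic to $K$ over $\F_q$. Since $f$ is defined over $\F_q$, inequality \eqref{eq-lower} says that $\mu(W_{lM})\geq q^{-l\,j(\phi)}$. As the sets $W_m$ decrease, $\mu(W_m)\geq q^{-\lceil m/M\rceil j(\phi)}$ for all $m$. Together these bounds show that $-m^{-1}\log_q\mu(W_m)$ converges to $\lambda'$. In particular $\lambda_K(f)=\lambda'$.

It remains to prove that $\lambda'=\lambda$. Lemma~\ref{lem-diverge} applies to every visible divisor, at a point lying over $\lri^n$. So $\lambda'=\lambda_K(f)\leq\lambda$. For the reverse inequality, let $\phi$ and $M$ be as above. Truncate the coefficients of $\phi$ at a power of $t$ beyond $M$ and $j(\phi)$. This gives $\phi'\in\F_q[t][u]^n$ with $v(f\circ\phi')=M$ and $v(\Jac\phi')\leq j(\phi)$. Lemma~\ref{lem-divisor}, for the $t$-adic valuation on $\F_q(t)$, yields a divisor $E$ with $\nu_E/N_E\leq j(\phi)/M$.

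The function field of $E$ embeds in the residue field $\F_q(u)$ of the Gauss valuation. This defines a dominant rational map $\A^n_{\F_q}\dashrightarrow E$, whose composite with $\rho$ is the polynomial map $\phi'$ modulo $t$. That polynomial map sends $\lri^n$ into $\lri^n$, and $\lri^n$ is Zariski dense. So $E$ is visible, and $\lambda\leq\lambda'$.\qed

\section{Conjugacy classes and double cosets in Chevalley groups}\label{sec-groups}

Let $G$, $H$ and $Y$ be as in the introduction, and fix a closed embedding $Y\subset\A^n_\Z$ given by equations of degree at most $d$. As in \cite[\S\S6--7]{BDOP}, the orbit counting lemma gives
\[
c(\lri/\p^m)=\frac{|Y(\lri/\p^m)|}{|H(\lri/\p^m)|}.
\]
The group scheme $H$ is smooth with connected fibres. Hence $|H(\lri/\p^m)|=|H(\kk)|\,q^{(m-1)\dim H}$ and $(q-1)^{\dim H}\leq|H(\kk)|\leq(q+1)^{\dim H}$. It follows that
\begin{equation}\label{eq-orbits}
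2^{-\dim H}\leq\frac{c(\lri/\p^m)}{q^{-m\dim H}\,|Y(\lri/\p^m)|}\leq2^{\dim H}.
\end{equation}

\subsection{Proof of Theorem \ref{thm-groups}}
(1) This follows from \eqref{eq-orbits} and Theorem~\ref{thm-count}(2).

(2) The scheme $Y$ contains the point $(1,1)$. By \eqref{eq-orbits} and Theorem~\ref{thm-lct}(2), the limit $\alpha(q)$ exists and equals $n-\dim H-\lambda(q)$. Here $\lambda(q)$ is the infimum of $\nu_E/N_E$ over the visible divisors over $\A^n_{\F_q}$, formed with the equations $f$ of $Y$. Theorem~\ref{thm-count}(1), for unramified extensions, gives $\alpha(q)\leq\alpha(q^l)$. Part (1) gives $\alpha(q)\leq\sup_me_m(p)/m$.

Every divisor over $\A^n_{\overline\F_p}$ is defined over some $\F_q$ over which it has a rational point. Being smooth, it then has a Zariski dense set of $\F_q[[t]]$-points, so it is visible. Thus $\inf_l\lambda(p^l)\leq\lct(f)$, the threshold being computed over $\overline\F_p$. By \eqref{eq-jets}, this says that $\sup_l\alpha(p^l)\geq\sup_me_m(p)/m$.

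(3) Put $\beta=\sup_m(e_m(p)+1)/m$, which is finite because $e_m(p)\leq m\dim G$. For a non-zero prime $\mathcal{P}$ of $\cO$ write $q=|\cO/\mathcal{P}|$, so that $\cO/\mathcal{P}^m\cong\F_q[t]/t^m$. By the Chinese remainder theorem the series is an Euler product. It converges at a real number $s$ if and only if
\begin{equation}\label{eq-euler}
\sum_{\mathcal{P}}\ \sum_{m\geq1}c(\cO/\mathcal{P}^m)\,q^{-ms}<\infty.
\end{equation}

Fix $m$, and choose $q_0$ such that some geometric component of $J_m(Y_{\F_p})$ of maximal dimension is defined over $\F_{q_0}$. By the Lang--Weil estimate and \eqref{eq-orbits}, $c(\F_q[t]/t^m)$ is at least a positive constant times $q^{e_m(p)}$ for all large powers $q$ of $q_0$. By the prime number theorem for function fields, $\sum q^{-1}$ diverges over the primes whose residue field contains $\F_{q_0}$. So \eqref{eq-euler} fails at $s=(e_m(p)+1)/m$, and the abscissa is at least $\beta$.

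Now let $s=\beta+2\eps$ with $\eps>0$, so that $e_m(p)-ms\leq-1-2\eps m$. The scheme $J_m(Y_{\F_p})\subset\A^{nm}$ is defined by equations of degree at most $d$. By B\'ezout's theorem, the degrees of its components add up to at most $d^{nm}$. An affine variety of degree $\delta$ and dimension $b$ has at most $\delta q^b$ points over $\F_q$. Hence $c(\F_q[t]/t^m)\leq B^mq^{e_m(p)}$, with $B$ independent of $q$ and $m$. If $q^\eps\geq2B$, the inner sum in \eqref{eq-euler} is therefore at most
\[
q^{-1}\sum_{m\geq1}(Bq^{-2\eps})^m\leq q^{-1-\eps},
\]
and these bounds have a finite sum over $\mathcal{P}$. Only finitely many primes remain. For each of them, part (1) bounds the inner sum by $q^{C-1}\sum_mq^{-\eps m}$, which is finite. So \eqref{eq-euler} holds, and the abscissa is $\beta$.\qed

\section{Some remarks}\label{sec-remarks}

\subsection{Representation zeta functions}
Let $\Gamma=G(\lri/\p^m)$ and $g\geq1$. By Frobenius' formula, $|\Gamma|^{2g-1}\sum_\chi\chi(1)^{2-2g}$ is the number of solutions of $[x_1,y_1]\cdots[x_g,y_g]=1$ in $\Gamma$, where $\chi$ runs over the irreducible characters. So Theorem~\ref{thm-count} also bounds the representation zeta function of $\Gamma$ at the non-negative even integers, for every $\lri$. Its values at other points are not given by such a count, and we obtain no analogue of Theorem~\ref{thm-groups}(3) for representation growth.

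\subsection{Rationality}
Theorem~\ref{thm-cells} gives a covering rather than a partition, its constant comes from a compactness argument, and it involves a loss of $q^{\eps m}$. It determines growth rates but not exact counts. In particular, we do not prove that Igusa's zeta function is rational in positive characteristic, nor that the infimum in Theorem~\ref{thm-lct}(2) is attained. For polynomials of fixed degree the loss enters through Proposition~\ref{prop-taylor}, where the coordinates are only nearly extremal. Some growth with $m$ is unavoidable, since already $f=x_1$ needs more than $m$ cells. This suggests the following.

\begin{question}
If no bound is imposed on the degrees of the cells, can the number $q^{\eps m+C}$ in Theorem~\ref{thm-cells} be replaced by $(qm)^C$, with $C$ depending only on $n$ and $r$?
\end{question}

\end{document}
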